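\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\title[Fluctuations in multispecies exclusion processes]{Gaussian fluctuations and hyperuniformity in multispecies exclusion processes on a ring}
\author{Claude}
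\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large-scale fluctuations of the stationary multispecies ASEP on a ring with $n$ distinct labels, including the continuous multispecies TASEP. Linear statistics of the labels fluctuate on the scale $n^{1/4}$, instead of the scale $n^{1/2}$ of a uniform permutation. They converge to an explicit Gaussian field that does not depend on the asymmetry parameter. We also show that the suppression of fluctuations does not require exact solvability: up to a logarithmic factor, the same order is an upper bound for every finite-range multispecies exclusion process with nonzero drift.
\end{abstract}

\keywords{multispecies, ASEP, correlation, multiline queue, hyperuniformity}
\maketitle

\section{Introduction}

The stationary distribution of the multispecies totally asymmetric simple exclusion process (TASEP) on a ring is far from uniform, although all its one-species projections are uniform. Ferrari and Martin~\cite{FM} described it by multiline queues, and Martin~\cite{Martin} extended the description to the partially asymmetric process (ASEP). A basic problem is to understand how the labels of the particles are correlated. In this paper, we solve this problem on the scale of the whole ring.

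The known exact formulas for correlations concern a fixed set of sites. Derrida, Janowsky, Lebowitz and Speer~\cite{DJLS} treated two species. Amir, Angel and Valk\'o~\cite{AAV} computed correlations on the line and discovered long convoys of nearly equal labels. Ayyer and Linusson~\cite{AyL} found two-point and three-point correlations on the ring, and Pahuja~\cite{Pahuja} treated adjacent sites in the ASEP. Aas and Linusson~\cite{AaL} introduced the continuous multispecies TASEP. Their conjecture on two adjacent particles was proved by Pahuja and De Sarkar~\cite{PS}.

Scaling limits are known for a narrow window of labels. On the line, such a window converges to the stationary horizon~\cite{BSS,ACH}; see~\cite{CGS,ACS} for the periodic setting. On a ring with $n$ particles the window contains only about $\sqrt n$ labels. Decoupling of two fixed densities is studied in~\cite{ACH,FG}. To our knowledge, the joint fluctuations of all $n$ labels have not been identified before, even in order of magnitude.

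Fix $q\in[0,1)$ and $L\ge n$. Place particles labelled $1,\dots,n$ on $\Z_L$, and give the vacant sites the label $n+1$. A label $i$ at $x$ and a label $j$ at $x+1$ are exchanged at rate $1$ if $i>j$, and at rate $q$ if $i<j$. In the stationary distribution, let $x_i\in\mathbb T=\mathbb R/\Z$ be the site of particle $i$ divided by $L$. For $q=0$ we also allow $L=\infty$, meaning the limit in law of $(x_1,\dots,x_n)$ as $L\to\infty$. This is the continuous multispecies TASEP. Define
\[
F_n(f,g)=\sum_{i=1}^n g(i/n)\bigl(f(x_i)-\E f(x_i)\bigr),
\]
where $f:\mathbb T\to\mathbb R$ has bounded variation, $g\in C^2[0,1]$ and $g(1)=0$. The last condition removes the fluctuations of the unlabelled particles. It is no restriction when $L=n$, since adding a constant to $g$ then leaves $F_n$ unchanged.

\begin{theorem}\label{thm:clt}
Let $n\to\infty$ with $n/L\to\alpha\in[0,1]$. Any finite collection of the variables $n^{-1/4}F_n(f,g)$ converges in law to a centred Gaussian vector, and the covariances converge as well. The limiting covariance for $(f,g)$ and $(\tilde f,\tilde g)$ is $\mathcal E(f,\tilde f)\,\mathcal I(g,\tilde g)$, where
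\begin{align*}
\mathcal E(f,\tilde f)&=\frac1{3\sqrt\pi}\int_0^1\!\!\int_0^1\frac{(f(x+t)-f(x))(\tilde f(x+t)-\tilde f(x))}{(t(1-t))^{3/2}}\,dx\,dt,\\
\mathcal I(g,\tilde g)&=\int_0^1g'(\rho)\,\tilde g'(\rho)\,\bigl(\rho(1-\alpha\rho)\bigr)^{3/2}\,d\rho .
\end{align*}
\end{theorem}

If $f$ is the indicator of an arc of length $\tau$, then $\mathcal E(f,f)=\frac{16}{3\sqrt\pi}\sqrt{\tau(1-\tau)}$. For instance, let $L=n$ and let $\omega_x$ be the label at site $x$. For every $q<1$ and $r/n\to\tau$,
\[
\frac{\omega_1+\dots+\omega_r-r(n+1)/2}{n^{5/4}}\ \Longrightarrow\ \mathcal N\Bigl(0,\ \frac{\sqrt\pi}{8}\sqrt{\tau(1-\tau)}\Bigr).
\]
For a uniform permutation, which is the case $q=1$, the scale is $n^{3/2}$. So the stationary permutation is \emph{hyperuniform} in the sense of~\cite{TS}, in spite of its convoys.

In the continuous model, one can also forget the positions and keep only the word of labels, as in~\cite{PS}. Then exactly one direction in the space of test functions has fluctuations of the usual size.

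\begin{corollary}\label{cor:word}
Let $\omega_1,\dots,\omega_n$ be the labels of the continuous multispecies TASEP, read from the point $0$. Let $g\in C^2[0,1]$, $\bar g=\int_0^1g$ and $0<\tau<1$. Put $\Sigma_n=\sum_{a\le\tau n}(g(\omega_a/n)-\bar g)$. Then $n^{-1/2}\Sigma_n\Rightarrow\mathcal N(0,(\bar g-g(1))^2\tau(1-\tau))$. If $\bar g=g(1)$, then
\[
n^{-1/4}\Sigma_n\ \Longrightarrow\ \mathcal N\Bigl(0,\ \frac{16}{3\sqrt\pi}\sqrt{\tau(1-\tau)}\int_0^1g'(\rho)^2\rho^{3/2}\,d\rho\Bigr).
\]
\end{corollary}

Our second theorem covers processes for which no description of the stationary distribution is known. Let $p:\Z\setminus\{0\}\to[0,\infty)$ have finite support generating $\Z$. Consider the chain on permutations of $n$ labels on $\Z_n$ in which $\omega_x$ and $\omega_{x+z}$ are exchanged at rate $p(z)$ whenever $\omega_x<\omega_{x+z}$.

\begin{theorem}\label{thm:univ}
Suppose that $\sum_zzp(z)\ne0$, and let $g:[0,1]\to\mathbb R$ be Lipschitz. There is a constant $C=C(p,g)$ such that, in any rotation invariant stationary distribution and for all $1\le r\le n$,
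\[
\Var\Bigl(\sum_{x=1}^rg(\omega_x/n)\Bigr)\le C\sqrt r\,\Bigl(1+\frac rn\sqrt{\log n}\Bigr).
\]
\end{theorem}

The exponent cannot be improved, by Theorem~\ref{thm:clt}. The drift assumption cannot be dropped, since symmetric rates give the uniform distribution.

Section~\ref{sec:pre} recalls multiline queues and rewrites them as a recursion on sets. Section~\ref{sec:zero} computes the covariance for $q=0$, and Section~\ref{sec:queue} gives the estimates needed for general $q$. We prove Theorem~\ref{thm:clt} and Corollary~\ref{cor:word} in Section~\ref{sec:clt}. Section~\ref{sec:univ} proves Theorem~\ref{thm:univ} by an independent, dynamical argument.

\section{Preliminaries}\label{sec:pre}

Throughout, $n$ is large. Constants may depend on $q$, $p$ and the test functions, but not on $n$, $L$ or the labels involved. We take $L<\infty$ unless stated otherwise. A set $A\subset\Z_L$ is identified with its periodic indicator sequence $(A_x)_{x\in\Z}$, and $A(I)=\sum_{x\in I}A_x$.

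\subsection{Projections}
Let $\eta^k$ be the set of sites with labels at most $k$. Merging consecutive labels turns a multispecies ASEP into one with fewer species; this is the \emph{projection principle}. In particular, $\eta^k$ is a uniform $k$-subset of $\Z_L$. Write
\[
X_f(A)=\sum_{x\in A}\Bigl(f(x/L)-\frac1L\sum_{y\in\Z_L}f(y/L)\Bigr),\qquad X_k(f)=X_f(\eta^k).
\]
Summation by parts gives
\begin{equation}\label{eq:parts}
F_n(f,g)=\sum_{k=1}^{n-1}a_kX_k(f),\qquad a_k=g\Bigl(\frac kn\Bigr)-g\Bigl(\frac{k+1}n\Bigr)=O(1/n).
\end{equation}
We write $\tilde a_k$ for the coefficients of $\tilde g$. Each $X_k$ has size $\sqrt n$, and we will see that $X_k$ and $X_{k'}$ are nearly independent when $|k-k'|\gg\sqrt n$. This explains the scale $n^{1/4}$.

By Hoeffding's theorem~\cite[Theorem 4]{Hoeffding}, the expectation of a convex function of a sample sum is no larger without replacement than with replacement. So Bernstein's inequality and the usual moment bounds apply to uniform subsets. In particular, if $A$ is uniform of size at most $n$, then
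\begin{equation}\label{eq:unif}
\Var\Bigl(\sum_xu_xA_x\Bigr)\le\frac nL\sum_xu_x^2,\qquad \|X_f(A)\|_4\le C\sqrt n .
\end{equation}

\subsection{Multiline queues}
A \emph{row} consists of a set $S\subset\Z_L$ of services and independent marks $(G_x)_{x\in\Z_L}$ with $\PP(G_x\ge j)=q^j$ for $j\ge0$. Its input is a collection of fewer than $|S|$ labelled customers at distinct sites. The customers are treated one at a time, in increasing order of label.

A customer takes the service at its own site if there is one and it is free. Otherwise it walks rightwards around the ring and asks each free service that it meets. The service at $x$ refuses the first $G_x$ requests made to it and accepts the next. A service inherits the label of its customer. The services left unused receive a new label, larger than those of the customers.

Since the marks are memoryless, a walking customer who faces $R$ free services takes the $j$th with probability $q^{j-1}/(1+q+\dots+q^{R-1})$. Thus this is Algorithm~2 of~\cite{Martin}. For $q=0$ it is the bully path procedure of~\cite{FM}.

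\begin{theorem}[{\cite{FM}, \cite[Theorem 1.2]{Martin}}]\label{thm:martin}
Suppose that the customers form a stationary multispecies ASEP, and that $S$ is an independent uniform subset of fixed size. Then the labelled services form a stationary multispecies ASEP with one more species.
\end{theorem}

Given $A$, $S$ and $G$, define nondecreasing maps of $\Z_{\ge0}$ by
\[
\varphi_x(j)=\begin{cases}j,&\text{if $x\in S\setminus A$ and $j\le G_x$},\\ j+A_x-S_x,&\text{otherwise}.\end{cases}
\]
The next lemma is a form of the abelian property of Diaconis and Fulton~\cite{DF}.

\begin{lemma}\label{lem:least}
Let $A$ be the set of sites of the customers with labels at most some given value. The equations $Q_x=\varphi_x(Q_{x-1})$, $x\in\Z_L$, have a least nonnegative solution $Q$. The set $\Phi$ of services taken by these customers is given by
\begin{equation}\label{eq:flow}
\Phi_x=A_x+Q_{x-1}-Q_x .
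\end{equation}
In particular, $\Phi=\Phi(A,S,G)$ does not depend on how $A$ is labelled.
\end{lemma}

\begin{proof}
Run the procedure for these customers only. Let $N_x$ be the number of crossings of the edge $(x,x+1)$ made so far. We claim that $N_x\le\varphi_x(N_{x-1})$ at all times, with equality at the end. This is clear if $x\notin S$. If $x\in S\setminus A$, the service absorbs exactly visit number $G_x+1$. If $x\in A\cap S$, exactly one customer stops at $x$. It is either the resident, or a visitor who arrives before the resident leaves. This proves the claim.

So the final $N$ is a solution, and~\eqref{eq:flow} for $N$ expresses conservation of customers. Let $Q'$ be any nonnegative solution. Then $N\le Q'$ at all times, by induction: just after a crossing of $(x,x+1)$ we have $N_x\le\varphi_x(N_{x-1})\le\varphi_x(Q'_{x-1})=Q'_x$.
\end{proof}

Let $1\le k_1<\dots<k_J\le n$. Take independent rows $(S^i,G^i)$, with $S^i$ uniform of size $k_i$, and set
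\[
A^{j,j}=S^j,\qquad A^{j,i}=\Phi(A^{j,i-1},S^i,G^i)\quad(i>j).
\]
Theorem~\ref{thm:martin}, Lemma~\ref{lem:least} and the projection principle show that, for every $i$,
\begin{equation}\label{eq:mlq}
(A^{1,i},\dots,A^{i,i})\ \text{ has the law of }\ (\eta^{k_1},\dots,\eta^{k_i}).
\end{equation}
Thus $A^{j,i}$ is a uniform subset, and it depends only on the rows $j,\dots,i$.

\subsection{The two-species process}\label{sec:two}
In the next two sections, $A$ and $S$ are independent uniform subsets of sizes $k<k'\le n$, and
\[
D=k'-k,\qquad Z(I)=S(I)-A(I).
\]
By~\eqref{eq:mlq}, the pair $(\Phi,S)$ has the law of $(\eta^k,\eta^{k'})$.

\begin{lemma}\label{lem:sandwich}
Let $Q^0_x=\max_{0\le u<L}\bigl(-Z(x-u,x]\bigr)$. Then $Q_x^0\le Q_x\le Q^0_x+\max_{y\in S}G_y$. In particular, $Q=Q^0$ when $q=0$.
\end{lemma}

\begin{proof}
We have $Q_x\ge Q_{x-1}+A_x-S_x$, with equality unless $x$ is an unused service. Summing gives the lower bound. Since $D\ge1$, there is a last unused service $y\in(x-L,x]$. Then $Q_y\le G_y$ and $Q_x=Q_y-Z(y,x]$, which gives the upper bound.
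\end{proof}

\section{Correlations for the case \texorpdfstring{$q=0$}{q=0}}\label{sec:zero}

In this section $q=0$, and we also allow $k=k'$. For $0<r<L$, write $Z_r=Z(0,r]$ and
\[
\psi_{k,k'}(r)=\psi_{k',k}(r)=\E\bigl(Z_r(Z_r-D)\bigr)_+,\qquad V_f(r)=\sum_{x\in\Z_L}\Bigl(f\bigl(\tfrac{x+r}L\bigr)-f\bigl(\tfrac xL\bigr)\Bigr)^2 .
\]
Two-point functions of the two-species TASEP are known~\cite{DJLS,AyL}. We need a form without cancellations, so that it can be summed over the labels.

\begin{proposition}\label{prop:exact}
We have
\[
\Cov(X_k(f),X_{k'}(f))=\frac14\sum_{r=1}^{L-1}\frac{\psi_{k,k'}(r)}{r(L-r)}\,V_f(r).
\]
\end{proposition}

\begin{proof}
Let $U=S\setminus\Phi$, with $U=\emptyset$ if $D=0$. By Lemma~\ref{lem:sandwich}, $x\in U$ if and only if $Z(y,x]>0$ for all $y<x$. So both $r$ and $L$ belong to $U$ if and only if all final segments of $(0,r]$ and of $(r,L]$ have positive $Z$.

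The cycle lemma~\cite{DM} says that a sequence of integers at most $1$, with sum $d>0$, has exactly $d$ rotations whose final segments all have positive sum. Given $Z_r$, we may rotate the two arcs separately without changing the law. Hence
\[
r(L-r)\,\PP(0,r\in U)=\E\bigl(Z_r(D-Z_r)\bigr)_+=\E\bigl[Z_r(D-Z_r)\bigr]+\psi_{k,k'}(r).
\]
Since $\E Z_r=Dr/L$ and $\E U_0=D/L$, this says that
\[
r(L-r)\Cov(U_0,U_r)=\psi_{k,k'}(r)-\Var Z_r .
\]
As $A$ is exchangeable and has fixed size, $\Var A(0,r]=-r(L-r)\Cov(A_0,A_r)$, and likewise for $S$. Therefore
\[
\Cov(U_0,U_r)-\Cov(A_0,A_r)-\Cov(S_0,S_r)=\frac{\psi_{k,k'}(r)}{r(L-r)}.
\]
Every rotation invariant random set $B$ of fixed size satisfies
\[
\Var X_f(B)=-\frac12\sum_{r=1}^{L-1}\Cov(B_0,B_r)V_f(r).
\]
Finally, $2\Cov(X_k,X_{k'})=\Var X_f(A)+\Var X_f(S)-\Var X_f(U)$.
\end{proof}

\begin{example}
Let $L=n=3$, $k=1$, $k'=2$, and let $f$ be the indicator of the site $0$. Then $\psi_{1,2}(r)=2/9$ and $V_f(r)=2$ for $r=1,2$. The formula gives $1/9$, which equals $\Cov(\one_{\omega_0\le1},\one_{\omega_0\le2})=1/3-2/9$.
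\end{example}

\begin{proposition}\label{prop:var0}
For $q=0$ we have $n^{-1/2}\Cov(F_n(f,g),F_n(f,\tilde g))\to\mathcal E(f,f)\,\mathcal I(g,\tilde g)$. Moreover, for an arc $I$ containing $\tau L$ sites,
\begin{equation}\label{eq:arc}
\Var F_n(\one_I,g)\le C\sqrt{n\tau}.
\end{equation}
\end{proposition}

\begin{proof}
Put $t=r/L$ and $\xi=Z_r-Dt$, so that $\psi_{k,k'}(r)=\E\bigl((\xi+Dt)(\xi-D(1-t))\bigr)_+$. We first show that
\begin{equation}\label{eq:dom}
\psi_{k,k'}(r)\le Cn\min\Bigl\{1,\frac n{t(1-t)D^2}\Bigr\}.
\end{equation}
By symmetry, assume $t\le1/2$. The product is positive only when $|\xi|>Dt$, and it is then at most $|\xi|(|\xi|+D)\le2\xi^2/t$. Since $\E\xi^2\le2nt$, we get $\psi_{k,k'}(r)\le4n$. This proves~\eqref{eq:dom} when $nt<1$, because $D\le n$. When $nt\ge1$ we have $\E\xi^4\le Cn^2t^2$, so that also $\psi_{k,k'}(r)\le2\E\xi^4/(D^2t^3)\le Cn^2/(tD^2)$.

Now let $r/L\to t\in(0,1)$, $k/n\to\rho\in(0,1)$ and $D/\sqrt n\to\theta$. By the central limit theorem for hypergeometric variables, $\xi/\sqrt n$ tends to a centred normal variable $\zeta$ of variance $\sigma^2=2\rho(1-\alpha\rho)t(1-t)$. The fourth moments are bounded, so
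\[
\psi_{k,k'}(r)/n\to\E\bigl((\zeta+\theta t)(\zeta-\theta(1-t))\bigr)_+ .
\]
Direct integration gives
\[
\int_0^\infty\bigl((\zeta+\theta t)(\zeta-\theta(1-t))\bigr)_+\,d\theta=\frac{1+2t}{6t^2}\,\zeta_-^3+\frac{3-2t}{6(1-t)^2}\,\zeta_+^3 .
\]
The two coefficients add up to $1/(6t^2(1-t)^2)$, and $\E\zeta_\pm^3=\sqrt{2/\pi}\,\sigma^3$. So the expectation of this integral is $\frac2{3\sqrt\pi}(\rho(1-\alpha\rho))^{3/2}(t(1-t))^{-1/2}$.

Let $\Psi_n(r)=n^{-1/2}\sum_{k,k'}a_k\tilde a_{k'}\psi_{k,k'}(r)$, where both orders of $k,k'$ occur. This is a Riemann sum in $\rho$ and $\pm\theta$. By~\eqref{eq:dom} and dominated convergence,
\[
|\Psi_n(r)|\le\frac C{\sqrt{t(1-t)}}\quad(t=r/L),\qquad \Psi_n(r)\to\frac4{3\sqrt\pi}\,\frac{\mathcal I(g,\tilde g)}{\sqrt{t(1-t)}}\quad(r/L\to t).
\]
By~\eqref{eq:parts} and Proposition~\ref{prop:exact},
\[
n^{-1/2}\Cov(F_n(f,g),F_n(f,\tilde g))=\frac1{4L}\sum_{r=1}^{L-1}\frac{V_f(r)}L\,\frac{\Psi_n(r)}{t(1-t)} .
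\]
Since $f$ has bounded variation, $V_f(r)/L$ is at most $Ct(1-t)$ and tends to $\int(f(x+t)-f(x))^2dx$. A second use of dominated convergence gives the limit. For $f=\one_I$ we have $V_f(r)/L\le2\min\{\tau,t,1-t\}$, which gives~\eqref{eq:arc}.
\end{proof}

\section{Correlations for general \texorpdfstring{$q$}{q}: Estimates for one queue}\label{sec:queue}

Now let $q\in[0,1)$ and put $\ell=\log^2n$. Call an event \emph{overwhelming} if its complement has probability $O(n^{-a})$ for every $a$, uniformly in $k$, $k'$ and $L$. For example, $\max_{y\in S}G_y\le\ell$ is overwhelming, and this maximum has $L^4$ norm $O(\ell)$. We first show that the queue length is a local function when $D\gg\sqrt n$.

\begin{lemma}\label{lem:local}
Let $D\ge\ell^3\sqrt n$, $K=\lceil\ell^3n/D\rceil$ and $w=\lceil\ell^4Ln/D^2\rceil$. There are variables $R_x\in[0,K]$, each given by the same function of $(A_y,S_y,G_y)_{x-w<y\le x}$, such that $\|Q_x-R_x\|_2=O(n^{-10})$.
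\end{lemma}

\begin{proof}
Note that $w\le2\ell^4Ln/D^2\le L/3$. For a fixed arc $I$, Bernstein's inequality shows that it is overwhelming that $A(I)$ and $S(I)$ are within $\ell(1+\sqrt{n|I|/L})$ of their means. Apply this to the at most $n+2$ arcs ending at $x$ whose length is $L$ or a multiple of $\lceil L/n\rceil$. For any other length $u$, round up in $A$ and down in $S$. We get, for all $u<L$,
\[
-Z(x-u,x]\le C\ell\bigl(1+\sqrt{nu/L}\bigr)-Du/L\le C\ell^2n/D .
\]
By Lemma~\ref{lem:sandwich}, the event $Q_x\le K$ is overwhelming for each $x$. The same Bernstein bound shows that $Z(x-w,x]\ge\ell K/3$ is overwhelming.

Run the recursion $Q_y^\pm=\varphi_y(Q^\pm_{y-1})$ on $(x-w,x]$, starting from $Q^-_{x-w}=0$ and $Q^+_{x-w}=K$. The gap $Q^+-Q^-$ is nonnegative and nonincreasing. Condition on $A$ and $S$, and reveal the marks from left to right. Call $y\in S\setminus A$ \emph{idle} if $G_y\ge Q^-_{y-1}$. The number of idle sites is $Q^-_x+Z(x-w,x]\ge Z(x-w,x]$.

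At each idle site, $G_y=Q^-_{y-1}$ with probability $1-q$, independently of the past. When this happens, a positive gap decreases by one. So if $Z(x-w,x]\ge\ell K/3$, the conditional probability that $Q^+_x\ne Q^-_x$ is at most
\[
\PP\bigl(\mathrm{Bin}(\lceil\ell K/3\rceil,1-q)<K\bigr)\le e^{-c\ell}.
\]
If $Q_{x-w}\le K$, then $Q^-_x\le Q_x\le Q_x^+$ by monotonicity. Hence, with $R_x=\min\{Q^-_x,K\}$, the event $R_x=Q_x$ is overwhelming. Since $Q_x\le n+\max_{y\in S}G_y$, the $L^2$ bound follows.
\end{proof}

By~\eqref{eq:flow}, the effect of one row on a linear statistic is
\begin{equation}\label{eq:delta}
\Delta=X_f(\Phi)-X_f(A)=\sum_xc_xQ_x,\qquad c_x=f\bigl(\tfrac{x+1}L\bigr)-f\bigl(\tfrac xL\bigr).
\end{equation}
Here $\sum_xc_x=0$ and $\sum_x|c_x|\le C$. Let $\Gamma_{k,k'}=\Cov(X_k(f),X_{k'}(\tilde f))$, and let $\Gamma^0_{k,k'}$ be the same quantity for $q=0$.

\begin{proposition}\label{prop:est}
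The following bounds hold for $k<k'$.
\begin{enumerate}
\item[(a)] If $f$ is Lipschitz and $D\ge\ell^3\sqrt n$, then $\E\Delta^2\le C\ell^{10}n^3/D^4$.
\item[(b)] $|\Gamma_{k,k'}|\le C\ell^6n^2/D^2$.
\item[(c)] $|\Gamma_{k,k'}-\Gamma^0_{k,k'}|\le C\ell\sqrt n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Lemma~\ref{lem:local}, we may replace $Q_x$ by $R_x$ in~\eqref{eq:delta}. The triples $(A_y,S_y,G_y)$ are exchangeable. So $\E R_xR_y$ takes one value $\beta\in[0,K^2]$ on all pairs $x,y$ whose windows are disjoint. Since $\sum_xc_x=0$ and $|c_x|\le C/L$,
\[
\E\Bigl(\sum_xc_xR_x\Bigr)^2=\sum_{x,y}c_xc_y(\E R_xR_y-\beta)\le\frac{CK^2w}L\le\frac{C\ell^{10}n^3}{D^4}.
\]

(b) If $D<\ell^3\sqrt n$, use $|\Gamma_{k,k'}|\le Cn$. Otherwise, the independence of $A$ and $S$ gives $\Gamma_{k,k'}=\E[\Delta X_{\tilde f}(S)]$, and we may again replace $Q_x$ by $R_x$. Let $W=(x-w,x]$, and let $b$ be the average of $\tilde f$ over the sites outside $W$. Given the triples in $W$, the expectation of $X_{\tilde f}(S)$ is
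\[
\sum_{y\in W}\bigl(\tilde f(y/L)-b\bigr)(S_y-k'/L).
\]
By~\eqref{eq:unif}, this has $L^2$ norm at most $C\sqrt{nw/L}$. Hence $|\E[R_xX_{\tilde f}(S)]|\le CK\sqrt{nw/L}\le C\ell^5n^2/D^2$. Now sum against $|c_x|$.

(c) The difference is $\sum_xc_x\E[(Q_x-Q_x^0)X_{\tilde f}(S)]$. Apply Lemma~\ref{lem:sandwich}, \eqref{eq:unif} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of Theorem~\ref{thm:clt} and Corollary~\ref{cor:word}}\label{sec:clt}

\subsection{Convergence of the covariances}\label{sec:cov}
By Proposition~\ref{prop:est}(b) and (c), replacing $q$ by $0$ changes $\Cov(F_n(f,g),F_n(\tilde f,\tilde g))$ by at most
\[
\frac Cn\sum_{D\ge1}\min\bigl\{\ell\sqrt n,\ \ell^6n^2/D^2\bigr\}=O(\ell^6n^{1/4}).
\]
So the limit in Proposition~\ref{prop:var0} holds for every $q$. Polarising in $f$, we find that
\[
n^{-1/2}\bigl[\Cov(F_n(f,g),F_n(\tilde f,\tilde g))+\Cov(F_n(f,\tilde g),F_n(\tilde f,g))\bigr]\to2\,\mathcal E(f,\tilde f)\,\mathcal I(g,\tilde g).
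\]
The difference of these two covariances is $\sum_{k,k'}(a_k\tilde a_{k'}-\tilde a_ka_{k'})\Gamma_{k,k'}$. Since $g,\tilde g\in C^2$, the coefficient is $O(|k-k'|/n^3)$. By Proposition~\ref{prop:est}(b), the difference is $O(\ell^7)$. This proves the convergence of the covariances.

\subsection{Convergence in law}
Suppose first that $f$ is Lipschitz. Write $F=F_n(f,g)$ and $X_k=X_k(f)$. We approximate $F$ in two steps by a sum with a short range of dependence. Set
\[
\delta=\tfrac1{30},\qquad s=\lfloor n^{1/2-\delta}\rfloor,\qquad J=\lfloor(n-1)/s\rfloor,\qquad M=\lceil n^{4\delta}\rceil .
\]

\emph{Step 1: merging labels.} Let $k^*=s\lfloor k/s\rfloor$ and $X_0=0$. Put
\[
F'=\sum_ka_kX_{k^*}=\sum_{j=1}^Jb_jX_{js},\qquad b_j=O(1/J).
\]
The variables $X_k-X_{k^*}$ are bounded by $Cs$, so their covariances are $O(s^2)$. For two indices at distance $D>n^{1/2+\delta}$, we instead expand the covariance into four terms and use Proposition~\ref{prop:est}(b). This gives
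\[
\E(F-F')^2\le\frac Cn\Bigl(n^{1/2+\delta}s^2+\sum_{D>n^{1/2+\delta}}\frac{\ell^6n^2}{D^2}\Bigr)=O(\ell^6n^{1/2-\delta}).
\]

\emph{Step 2: ignoring distant rows.} Realise $F'$ by~\eqref{eq:mlq} with $k_j=js$, so that $F'=\sum_jb_jX_f(A^{j,J})$. Define
\[
F''=\sum_{j=1}^Jb_jX_f\bigl(A^{j,\min\{j+M,J\}}\bigr),\qquad \Delta_{j,u}=X_f(A^{j,j+u})-X_f(A^{j,j+u-1}).
\]
Then $F'-F''=\sum_{u>M}\sum_{j\le J-u}b_j\Delta_{j,u}$. The set $A^{j,j+u-1}$ is uniform and independent of row $j+u$. So Proposition~\ref{prop:est}(a) applies to $\Delta_{j,u}$, with $D=us\ge\ell^3\sqrt n$. Moreover, $\Delta_{j,u}$ is centred and is independent of $\Delta_{j',u}$ when $|j-j'|>u$. Therefore
\[
\|F'-F''\|_2\le C\sum_{u>M}\Bigl(\frac uJ\cdot\frac{\ell^{10}n^3}{(us)^4}\Bigr)^{1/2}\le\frac{C\ell^5n^{3/2}}{s^2\sqrt{JM}}=O(\ell^5n^{1/4-\delta/2}).
\]

\emph{Step 3: normal approximation.} Both errors are $o(n^{1/4})$. The two steps are linear and use the same rows for all test functions. So they also apply when $F$ is a finite linear combination of statistics $F_n(f,g)$ with Lipschitz $f$. By Section~\ref{sec:cov}, the variance $\sigma_n^2$ of $n^{-1/4}F''$ has the required limit. We may assume that this limit is positive.

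Write $n^{-1/4}F''=\sum_j\xi_j$, where $\xi_j$ is centred and depends only on the rows $j,\dots,j+M$. By~\eqref{eq:unif}, $\|\xi_j\|_4\le Cn^{-1/4-\delta}$. Stein's bound for locally dependent sums~\cite[Section 3.2]{Ross} states that the Wasserstein distance from $\sigma_n^{-1}\sum_j\xi_j$ to a standard normal variable is at most
\[
\frac{CM^2}{\sigma_n^3}\sum_j\E|\xi_j|^3+\frac{CM^{3/2}}{\sigma_n^2}\Bigl(\sum_j\E\xi_j^4\Bigr)^{1/2}.
\]
This is $O(n^{6\delta-1/4})$ and tends to zero. By the Cram\'er--Wold device, Theorem~\ref{thm:clt} holds for Lipschitz $f$.

If $f$ only has bounded variation, let $f_\varepsilon$ be a mollification of $f$. Then $\mathcal E(f-f_\varepsilon,f-f_\varepsilon)\to0$ by dominated convergence. By Section~\ref{sec:cov}, $n^{-1/4}F_n(f-f_\varepsilon,g)$ tends to zero in $L^2$ as $n\to\infty$ and then $\varepsilon\to0$. This proves the theorem for finite $L$.

\subsection{The continuous multispecies TASEP}
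Let $q=0$. For fixed $n$, the statistics $F_n(f,g)$ are bounded. They converge in law as $L\to\infty$, since each limiting $x_i$ is uniform and $f$ has countably many discontinuities. Given finitely many of them, choose $L_n\ge n^2$ so large that their joint law and covariances are within $1/n$ of those for $L=\infty$. The theorem for the sequence $L_n$ then gives the theorem for $L=\infty$. This completes the proof of Theorem~\ref{thm:clt}. The bound~\eqref{eq:arc} also passes to the limit.

\begin{proof}[Proof of Corollary~\ref{cor:word}]
Subtracting a constant, assume $g(1)=0$. Let $y$ be the position of the $\lfloor\tau n\rfloor$th particle after $0$, and write $F[u]=F_n(\one_{[0,u]},g)$. Then
\[
\Sigma_n=F[y]+n\bar g\,(y-\tau)+O(1).
\]
The unlabelled positions are those of $n$ independent uniform points, so $\sqrt n(y-\tau)\Rightarrow\mathcal N(0,\tau(1-\tau))$. By Theorem~\ref{thm:clt}, it is enough to show that $F[y]-F[\tau]=o(n^{1/4})$ in probability.

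With probability tending to one, $y$ lies in the arc of radius $n^{-1/2}\log n$ around $\tau$. Bisect this arc repeatedly until the pieces have length of order $n^{-7/8}$. By~\eqref{eq:arc}, the maximum of $|F_n(\one_I,g)|$ over the pieces $I$ of length $h$ has second moment at most
\[
\frac{C\log n}{h\sqrt n}\sqrt{nh}\le Cn^{7/16}\log n .
\]
There are $O(\log n)$ lengths, and with probability tending to one every smallest piece contains $O(n^{1/8})$ particles. So the oscillation of $F[u]$ over the arc is $O(n^{7/32}\log^2n)$ in probability.
\end{proof}

\section{A dynamical approach and the proof of Theorem~\ref{thm:univ}}\label{sec:univ}

Multiline queues are not available for general $p$. Instead, we use the fact that density fluctuations of $\eta^k$ travel at a speed that depends on $k$. In a stationary state, modes with different speeds are uncorrelated; compare~\cite{GS}. We need a quantitative form of this principle for $n$ closely spaced speeds.

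After reflecting the ring and rescaling time, we assume that $\sum_zzp(z)=1$. In this section the TASEP has rightward jumps at rate $1$. For a density $\rho\in(0,1)$, write $\chi=\rho(1-\rho)$ and $v=1-2\rho$.

\subsection{The TASEP on the line}
Let $Y_t$ be the position of a second class particle started at $0$, when the other sites of $\Z$ are occupied independently with probability $\rho$. Its fluctuations have order $t^{2/3}$~\cite{BS}, and tail bounds were proved in~\cite{LS}. We need to know the dependence on $\rho$, so we include a proof. It follows the method of~\cite{EJS}, which rests on an identity going back to Rains~\cite{Rains}.

\begin{lemma}\label{lem:tail}
There is an absolute constant $c>0$ such that, for all $t,u>0$,
\[
\PP(|Y_t-vt|>u+1)\le2\exp\bigl(-c\min\{\chi u,\,u^3/t^2\}\bigr).
\]
Consequently, $\E(Y_t-vt)^2\le C(t^{4/3}+\chi^{-2})$.
\end{lemma}

\begin{proof}
Define heights by $N_0(0)=0$ and $N_t(x-1)-N_t(x)=\eta_x(t)$, where $N_t(0)$ counts the jumps from $0$ to $1$. When the clock of the edge $(x,x+1)$ rings, $N(x)$ is replaced by $\min\{N(x-1),N(x+1)+1\}$. Fix $t$ and $x=\lceil vt+u\rceil$, and put
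\[
\varrho(\beta)=\frac{e^\beta}{1+e^\beta},\qquad \Lambda(\beta)=t\varrho(\beta)+x\log(1-\varrho(\beta)).
\]
Let $\mathsf m$ be the product law with density $a=\varrho(\beta_1)$ on the sites $y\le0$ and $b=\varrho(\beta_2)$ on the sites $y>0$. Write $N^{\beta_1,\beta_2}$ for $N_t(x)$ under this initial law. We claim that
\begin{equation}\label{eq:rains}
\E\exp\bigl((\beta_2-\beta_1)N^{\beta_1,\beta_2}\bigr)=\exp\bigl(\Lambda(\beta_2)-\Lambda(\beta_1)\bigr).
\end{equation}
Let $\mathcal G$ be the generator of the semigroup $\phi\mapsto\E^\eta[e^{(\beta_2-\beta_1)N_t(0)}\phi(\eta(t))]$. It is a bounded perturbation of the TASEP generator, so local functions form a core. For local $\phi$, the edge $(y,y+1)$ contributes $\int(\eta_{y+1}-\eta_y)\phi\,d\mathsf m$ to $\int\mathcal G\phi\,d\mathsf m$. For $y=0$ this uses $e^{\beta_2-\beta_1}=b(1-a)/(a(1-b))$. The sum telescopes to $(b-a)\int\phi\,d\mathsf m$. Thus $\mathsf m$ is an eigenmeasure of the semigroup with eigenvalue $e^{(b-a)t}$. Now take $\phi=\exp((\beta_2-\beta_1)(N(x)-N(0)))$, whose integral is $((1-b)/(1-a))^x$. This proves~\eqref{eq:rains}.

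Iterating the update rule gives $N_t(x)=\min_y\{N_0(y)+w_y\}$, where $y$ ranges over a finite set, and both this set and the $w_y$ depend only on the clocks. Separating $y<0$ from $y\ge0$, we get
\[
N_t(x)=\min\{\eta_0+M^-,\,M^+\}.
\]
Here $M^-$ is an increasing function of the initial values $(\eta_y)_{y<0}$, and $M^+$ is a decreasing function of $(\eta_y)_{y>0}$. We have $Y_t>x$ if and only if changing $\eta_0$ from $0$ to $1$ raises $N_t(x)$, that is, $M^-<M^+$. On this event, $N_t(x)=\eta_0+M^-$ for every smaller initial configuration.

Let $\rho=\varrho(\beta)$ and $0<\theta\le1/2$. Couple all initial laws monotonically and use the same clocks. Then $N^{\beta-\theta,\beta}=N^{\beta-\theta,\beta-2\theta}$ on $\{Y_t>x\}$. By the Cauchy--Schwarz inequality and~\eqref{eq:rains},
\begin{align*}
\PP(Y_t>x)&\le\E\exp\bigl(\tfrac\theta2(N^{\beta-\theta,\beta}-N^{\beta-\theta,\beta-2\theta})\bigr)\\
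&\le\exp\tfrac12\bigl(\Lambda(\beta)-2\Lambda(\beta-\theta)+\Lambda(\beta-2\theta)\bigr).
\end{align*}
We have $\Lambda''=\varrho(1-\varrho)(t(1-2\varrho)-x)$, and $\chi/e\le\varrho(1-\varrho)\le e\chi$ on $[\beta-2\theta,\beta]$. Choose $\theta=\min\{1/2,u/(24\chi t)\}$. Then $\Lambda''\le-\chi u/(2e)$ on this interval, so $\PP(Y_t>x)\le\exp(-\theta^2\chi u/(4e))$. This bounds the upper tail. The lower tail follows by exchanging particles and holes.
\end{proof}

\subsection{The TASEP on a ring}
Fix $\kappa=2\pi m/n$ with $1\le m\le n/2$. From now on,
\[
X=\sum_{x\in\Z_n}e^{i\kappa x}\eta_x,\qquad T=c_0\,n^{3/2}/\sqrt{\log n},
\]
where $c_0$ is a small absolute constant. In this subsection and the next, norms and inner products refer to the product law of density $\rho$. Let $P_t^0$ be the TASEP semigroup on $\Z_n$.

\begin{lemma}\label{lem:transfer}
If $\chi\ge n^{-1/3}$ and $0\le t\le T$, then $\langle P^0_tX,X\rangle=n\chi\,\E e^{i\kappa Y_t}+O(n^{-5})$.
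\end{lemma}

\begin{proof}
Let $P_s^\Z$ be the semigroup on the line and $h_s=P_s^\Z\eta_0$. Adding a particle at $y$ increases $h_s$ by a quantity in $[0,1]$ whose mean is $\PP(Y_s=-y)$. In particular, $\Cov(h_s,\eta_y)=\chi\PP(Y_s=-y)$. Let $\tilde h_s$ be the conditional expectation of $h_s$ given the sites in $I_s=\{y:|y+vs|\le n/4\}$. By the Efron--Stein inequality and Lemma~\ref{lem:tail}, if $c_0$ is small then
\[
\|h_s-\tilde h_s\|^2\le\PP(|Y_s-vs|>n/4)\le n^{-20}\qquad(s\le T).
\]
Hence $\|P^\Z_\tau\tilde h_s-\tilde h_{s+\tau}\|\le2n^{-10}$ when $s+\tau\le T$.

Let $\tau\le1$. Identify $\Z_n$ with an interval of $n$ integers that contains $I_s\cup I_{s+\tau}$ with margins of length at least $n/5$. Use the same clocks and initial values in this interval on the line and on the ring. Except with probability $O(e^{-cn})$, each margin has an edge whose clock does not ring before time $\tau$. The two processes then agree on $I_s$. So on the ring,
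\[
\|P^0_\tau\tilde h_s-\tilde h_{s+\tau}\|\le3n^{-10}.
\]
Since $P^0_\tau$ is a contraction, adding at most $n^2$ such steps gives $\|P^0_t\eta_0-\tilde h_t\|\le3n^{-8}$. Finally, rotation invariance gives $\langle P^0_tX,X\rangle=n\langle P_t^0\eta_0,X\rangle$, and
\[
\langle\tilde h_t,X\rangle=\chi\sum_{y\in I_t}e^{-i\kappa y}\,\PP(Y_t=-y)=\chi\,\E e^{i\kappa Y_t}+O(n^{-20}).\qedhere
\]
\end{proof}

\subsection{Comparison with a finite-range process}
Let $\nabla_{x,y}\phi$ be the change in $\phi$ when $\eta_x$ and $\eta_y$ are exchanged, and let $\cL_{x,y}=\eta_x(1-\eta_y)\nabla_{x,y}$. The one-species generators on the ring are
\[
\cL=\sum_{x,z}p(z)\cL_{x,x+z},\qquad \cL^0=\sum_x\cL_{x,x+1}.
\]
Put $\cD(\phi)=\sum_x\|\nabla_{x,x+1}\phi\|^2$. We have $-\re\langle\cL\phi,\phi\rangle=\frac14\sum_{x,z}p(z)\|\nabla_{x,x+z}\phi\|^2$. This lies between two positive constant multiples of $\cD(\phi)$, because each kind of transposition is a product of boundedly many nearby transpositions of the other kind.

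For the stationary process with generator $\cL$ and density $\rho$, define the spectral measure $\mu_\rho$ by $\E[X(t)\overline{X(0)}]=\int e^{i\nu t}\mu_\rho(d\nu)$. Its total mass is $n\chi$. For $\lambda>0$, let $\phi=\lambda(\lambda+i\kappa v-\cL)^{-1}X$ and $\cK(\lambda)=\re\langle X-\phi,X\rangle$. Then
\begin{align}
\cK(\lambda)&=\int\frac{(\nu-\kappa v)^2}{\lambda^2+(\nu-\kappa v)^2}\,\mu_\rho(d\nu)=\frac12\int_0^\infty\lambda e^{-\lambda t}d(t)^2\,dt,\label{eq:K1}\\
\cK(\lambda)&=\|X-\phi\|^2-\lambda^{-1}\re\langle\cL\phi,\phi\rangle,\label{eq:K2}
\end{align}
where $d(t)^2=\E|X(t)-e^{i\kappa vt}X(0)|^2$. The first line follows by writing the resolvent as a Laplace transform. The second follows from $\lambda(X-\phi)=(i\kappa v-\cL)\phi$. Let $\phi^0$, $\cK^0$ and $d^0$ be the same objects for $\cL^0$.

The comparison in the next proof is a version of Sethuraman's equivalence of resolvent norms~\cite{Seth}. Quastel and Valk\'o~\cite{QV} used that equivalence to study the diffusivity on the line.

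\begin{lemma}\label{lem:K}
If $1/T\le\lambda\le\kappa\le1$ and $\chi\ge\kappa^{1/3}$, then $\cK(\lambda)\le Cn\kappa^2\lambda^{-4/3}$.
\end{lemma}

\begin{proof}
Note that $\chi\ge n^{-1/3}$ and $\chi^{-2}\le\lambda^{-4/3}$. For $t\le1/\lambda$, Lemmas~\ref{lem:tail} and~\ref{lem:transfer} give
\[
d^0(t)^2=2n\chi\,\E\bigl[1-\cos\kappa(Y_t-vt)\bigr]+O(n^{-5})\le Cn\kappa^2\lambda^{-4/3}.
\]
By stationarity, $d^0$ is subadditive. So the same bound, multiplied by $(1+\lambda t)^2$, holds for all $t$. By~\eqref{eq:K1}, the lemma holds for $\cK^0$. It remains to show that $\cK\le C\cK^0$.

Since $\sum_zzp(z)=1$, the operator $\cL-\cL^0$ is the sum over $x\in\Z_n$ and $z>0$ of $p(z)B^+_{x,z}+p(-z)B^-_{x,z}$, where
\[
B^+_{x,z}=\cL_{x,x+z}-\sum_{j=0}^{z-1}\cL_{x+j,x+j+1},\qquad B^-_{x,z}=\cL_{x+z,x}+\sum_{j=0}^{z-1}\cL_{x+j,x+j+1}.
\]
Let $\mathsf E$ denote averaging over all permutations of the sites $x,\dots,x+z$. Clearly $B^\pm_{x,z}\mathsf E=0$. For $y,y'$ in this block we have $\mathsf E\cL_{y,y'}h=\mathsf E[(\eta_{y'}-\eta_y)h]$, so $\mathsf EB^\pm_{x,z}=0$ by telescoping. Hence
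\[
|\langle B^\pm_{x,z}h,h'\rangle|\le C\|h-\mathsf Eh\|\,\|h'-\mathsf Eh'\|.
\]
Also $\|h-\mathsf Eh\|^2\le C\sum_{j<z}\|\nabla_{x+j,x+j+1}h\|^2$. Summing over the blocks, we obtain
\[
|\langle(\cL-\cL^0)h,h'\rangle|\le C\sqrt{\cD(h)\cD(h')},
\]
with $C$ independent of $\rho$. Now $h=\phi-\phi^0$ satisfies $(\lambda+i\kappa v-\cL)h=(\cL-\cL^0)\phi^0$. Pairing with $h$ and taking real parts gives $\lambda\|h\|^2+\cD(h)\le C\cD(\phi^0)$. By~\eqref{eq:K2} and the triangle inequality, $\cK\le C\cK^0$.
\end{proof}

\subsection{Summing over the labels}
Run the multispecies process in stationarity for all real times. Each $\eta^k$ evolves with generator $\cL$. It is uniformly distributed, since this chain is doubly stochastic and irreducible. Let $X_k$ be the value of $X$ at $\eta^k$ at time $0$.

The time shifts form a unitary group on the $L^2$ space of the multispecies process. Let $\Pi$ be its spectral resolution, and put $\mu_k(E)=\|\Pi(E)X_k\|^2$. The measure $\mu_k$ depends only on the one-species dynamics, has mass at most $n$, and satisfies
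\[
\mu_\rho=\sum_{k=0}^n\binom nk\rho^k(1-\rho)^{n-k}\mu_k .
\]
Set $\rho_k=(k+1)/(n+2)$, $\gamma_k=\kappa(1-2\rho_k)$ and $\lambda_0=2\max\{\kappa^{3/2},1/T\}$.

\begin{lemma}\label{lem:width}
If $\lambda_0\le\lambda\le\kappa$, then $\sum_k\mu_k\{|\nu-\gamma_k|>\lambda\}\le Cn^2\kappa^2\lambda^{-4/3}$.
\end{lemma}

\begin{proof}
The assumption forces $\kappa\le1$. The beta density $(n+1)\binom nk\rho^k(1-\rho)^{n-k}$ has mean $\rho_k$ and variance at most $1/(4n)$. So it gives mass at least $1/2$ to $\{|\rho-\rho_k|\le n^{-1/2}\}$. On this set, $|\kappa v-\gamma_k|\le2\kappa n^{-1/2}\le\lambda/2$. Therefore
\[
\sum_k\mu_k\{|\nu-\gamma_k|>\lambda\}\le2(n+1)\int_0^1\mu_\rho\{|\nu-\kappa v|>\lambda/2\}\,d\rho .
\]
Where $\chi\ge\kappa^{1/3}$, the integrand is at most $2\cK(\lambda/2)\le Cn\kappa^2\lambda^{-4/3}$, by~\eqref{eq:K1} and Lemma~\ref{lem:K}. Elsewhere it is at most $n\chi$. That part of the integral is at most $Cn\kappa^{2/3}\le Cn\kappa^2\lambda^{-4/3}$.
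\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $H_m=\sum_xe^{i\kappa x}g(\omega_x/n)=\sum_{k=1}^{n-1}a_kX_k$, with $a_k=O(1/n)$ as in~\eqref{eq:parts}. We claim that
\begin{equation}\label{eq:mode}
\E|H_m|^2\le\frac{Cn\lambda_0}\kappa\le C\Bigl(\sqrt{nm}+\frac{\sqrt{n\log n}}m\Bigr).
\end{equation}
Since $\E|H_m|^2\le Cn$ always holds, we may assume that $\lambda_0\le\kappa$.

Suppose that every real number lies in at most $R$ of the sets $E_k$. Then $\sum_k\|\Pi(E_k)h\|^2\le R\|h\|^2$ for every $h$. By duality and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:overlap}
\Bigl\|\sum_ka_k\Pi(E_k)X_k\Bigr\|^2\le R\sum_ka_k^2\,\mu_k(E_k).
\end{equation}
Let $\lambda_j=2^j\lambda_0$, and let $j^*\ge1$ be the first index with $\lambda_{j^*}>\kappa$. For each $k$, partition the real line into the sets
\begin{gather*}
E_{k,0}=\{|\nu-\gamma_k|\le\lambda_0\},\qquad E_{k,j^*}=\{|\nu-\gamma_k|>\lambda_{j^*-1}\},\\
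E_{k,j}=\{\lambda_{j-1}<|\nu-\gamma_k|\le\lambda_j\}\quad(0<j<j^*).
\end{gather*}
The $\gamma_k$ have spacing $2\kappa/(n+2)$. So for each $j$, the sets $E_{k,j}$ overlap at most $Cn\lambda_j/\kappa$ times; for $j=j^*$ this holds because there are fewer than $n$ sets. For $j=0$, the right side of~\eqref{eq:overlap} is then at most $Cn\lambda_0/\kappa$. For $j\ge1$, Lemma~\ref{lem:width} bounds it by
\[
Cn\kappa\lambda_j^{-1/3}\le C\,2^{-j/3}n\kappa^{1/2}\le C\,2^{-j/3}n\lambda_0/\kappa .
\]
Summing the square roots over $j$ proves~\eqref{eq:mode}.

Let $\tau=r/n$. The $m$th Fourier coefficient of the indicator of $\{1,\dots,r\}$ has modulus at most $\min\{\tau,1/|m|\}$ for $0<|m|\le n/2$. The zero mode of $g(\omega_x/n)$ is deterministic, and the other modes are orthogonal by rotation invariance. Hence
\begin{align*}
\Var\Bigl(\sum_{x=1}^rg(\omega_x/n)\Bigr)&\le C\sum_{m\ge1}\min\{\tau^2,m^{-2}\}\Bigl(\sqrt{nm}+\frac{\sqrt{n\log n}}m\Bigr)\\
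&\le C\bigl(\sqrt{n\tau}+\tau^{3/2}\sqrt{n\log n}\bigr),
\end{align*}
which is the required bound.
\end{proof}

\begin{remark}
Letting $n\to\infty$ with $r$ fixed gives the bound $C\sqrt r$ for every local limit of these measures. In particular, it holds for sums of $r$ consecutive speeds in the TASEP speed process; see~\cite[Theorem 1.5]{Martin} and the discussion after it. We expect that the logarithm in Theorem~\ref{thm:univ} can be removed, and that Theorem~\ref{thm:clt} holds for every finite-range $p$ with nonzero drift. Neither statement is proved here.
\end{remark}

\end{document}
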